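\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\row}{\mathrm{row}}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Mass-Gaps for Bosonic Membranes, Uniformly in $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the matrix regularized bosonic membrane in flat spacetime has a mass-gap that survives the 't~Hooft limit, for every sufficiently large fixed number $d$ of transverse directions. With $m^3=(d-1)\lambda$, the gap lies between $m(1-C/d)$ and $m$ for all large $N$, where $C$ is an absolute constant. The two lowest gauge invariant excitations are a traceless symmetric tensor at $2m$ and a scalar at $\sqrt6\,m$, with the same relative accuracy. We also prove that the first correction to the planar gap is $-(\frac{449}{480}-\frac{\sqrt5}{3})\frac md$. The method is non-perturbative. The commutator potential is shown to agree with a uniformly convex function on a set that carries nearly all the weight of every low lying state.
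\end{abstract}

\section{Introduction and Summary}

In this paper we determine the bottom of the spectrum of
\begin{equation}\label{H}
H=-\frac12\nabla^2-\frac{\lambda}{2N}\sum_{1\le i<j\le d}\Tr[X_i,X_j]^2 ,
\end{equation}
with errors that are uniform in $N$. The $X_i$ are traceless Hermitian $N\times N$ matrices, $\nabla^2$ is the Laplacian of the metric $\sum_i\Tr dX_i^2$, and $\lambda$ is the 't~Hooft coupling. This is the regularized light cone Hamiltonian of a bosonic membrane in $d+2$ flat dimensions \cite{hoppe}, also called the bosonic BFSS model. It commutes with $SU(N)\times O(d)$. We let it act on all square integrable functions, and we also treat its restriction to gauge invariant states.

The potential vanishes on commuting matrices. Simon and L\"uscher showed that the spectrum is nevertheless discrete \cite{simon,luscher}, so there is a gap at each finite $N$. Their argument does not say whether the gap closes as $N\to\infty$. The difficulty is that the ground state energy is of order $N^2$, while the expected gap is of order one.

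Gap equations \cite{kl} suggest that the gap stays open. Using resummed perturbation theory, Agarwal \cite{ag} obtained the mass
\begin{equation}
m=\big((d-1)\lambda\big)^{1/3},
\end{equation}
with a two loop correction factor $1-\frac1{6(d-1)}$. He proposed that $1/d$ controls both the gap and a spin chain expansion of the gauge invariant spectrum. A systematic but formal $1/d$ expansion was given by Mandal, Mahato and Morita \cite{mmm}, following the treatment of the matrix integral in \cite{hnt}; see \cite{ydri} for a recent extension. The gap has been measured on the lattice at $d=9$ \cite{fo}. The rigorous information at large $N$ comes from the bootstrap \cite{lz,cho}, which bounds gaps from \emph{above}. To our knowledge, no lower bound that stays positive as $N\to\infty$ was known for (\ref{H}), for any $d$. Our result is the following, where all levels are measured from the ground state energy $E_0$.

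\begin{theorem}
There are absolute constants $K,C$ such that the following holds for all $N,d\ge K$.

{\bf (a)} $H$ has exactly one excited level $\Delta$ below $1.9\,m$. It is a single multiplet, in the adjoint of $SU(N)$ and the vector of $O(d)$, and
\[ m(1-C/d)\le\Delta\le m .\]

{\bf (b)} The gauge invariant excited states below $2.9\,m$ consist of one traceless symmetric tensor of $O(d)$, at $\Delta_2$, and one scalar, at $\Delta_0$. Moreover
\[ 2m(1-C/d)\le\Delta_2\le2m,\qquad \sqrt6\,m(1-C/d)\le\Delta_0\le\sqrt6\,m .\]

{\bf (c)} As $d\to\infty$, uniformly in $N\ge d$,
\[ \Delta=m\left[1-\Big(\frac{449}{480}-\frac{\sqrt5}{3}\Big)\frac1d+o\Big(\frac1d\Big)\right].\]
\end{theorem}

The new content is the lower bounds, the exact counting of levels, and the proof of (c). At $N=\infty$ the upper bound in (a) follows from equations (7) and (D1) of \cite{lz}. The leading values in (b) are those suggested by the formal large $d$ saddle point. The coefficient in (c), about $0.190$, replaces the $1/6$ of \cite{ag}. If $(\lambda d)^{1/3}$ is used in place of $m$, it becomes $\frac{203}{160}-\frac{\sqrt5}3$, the number found formally in the Polyakov loop action of \cite[eq.~(4.28)]{mmm}. The constant $K$ is large and we have not computed it. In particular we make no claim about $d=9$.

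Section 2 collects notation and known results. In section 3 we use the fact that each matrix is Gaussian when the others are held fixed. This turns the gap equation into a closed system of inequalities, which confines the low temperature state to an explicit set $\Omega$. In section 4 we show that on $\Omega$ the potential coincides with a uniformly convex function, and we deduce a gap. Convexity has been used in this spirit for locally convex matrix integrals \cite{gs} and for strongly coupled lattice gauge theory \cite{szz}, and a priori bounds for non-convex matrix integrals appear in \cite{gms}. Here there is no bare mass and no small coupling, so the convexity has to be generated dynamically. In section 5 we sharpen the gap by exact sum rules and complete the proof. The Gaussian estimates are in the appendix.

\section{The Matrix Model and Convex Potentials: A Brief Review}

Let $\g$ be the space of traceless Hermitian matrices, and let $n=d(N^2-1)=\dim\g^d$. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for Euclidean (Hilbert--Schmidt) norms and inner products, and $\|\cdot\|$ for operator norms. For a random operator, $\|\cdot\|_q$ is the $L^q$ norm of its operator norm. Let $\pi$ be the projection of a matrix onto its traceless part, and $\pi_0=1-\pi$. An orthonormal basis $T_a$ of $\g$ satisfies
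\begin{equation}\label{cas}
\sum_aT_aYT_a=\Tr Y-Y/N,\qquad \sum_a\ad_{T_a}^2=2N\ \text{ on }\g ,
\end{equation}
where $\ad_XY=[X,Y]$.

We rescale $X$ and measure energies in units of $m$. Then $H=-\frac12\nabla^2+V$, with
\begin{equation}
V=\frac\kappa2\sum_{i<j}|[X_i,X_j]|^2=\frac14\langle X,MX\rangle,\qquad
M=\kappa\sum_j\ad_{X_j}^2,\qquad\kappa=\frac1{N(d-1)} .
\end{equation}
Here $M$ acts on each component of $X$. One has $\nabla V=MX$ and, by (\ref{cas}), $\nabla^2V=2|X|^2$.

For $A,B\in\g^d$ we define three operators, acting on $\mathbb C^N$, on $N\times N$ matrices and on $(\mathbb C^N)^d$ respectively:
\[
S(A,B)=\sum_iA_iB_i,\qquad\Phi(A,B)Y=\sum_iA_iYB_i,\qquad
\langle y,\Gamma(A,B)z\rangle=\sum_{i,j}\langle A_iy_j,B_jz_i\rangle .
\]
By Cauchy--Schwarz each has norm at most $\|A\|_\row\|B\|_\row$, where $\|A\|_\row^2=\|\sum_iA_i^2\|$. When the arguments are omitted they are $(X,X)$. Thus $MY=\kappa\{S,Y\}-2\kappa\Phi Y$.

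The letter $C$ denotes absolute constants, and $o(1)$ refers to $\min(N,d)\to\infty$. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$ in this limit. We put $p=(Nd)^{1/4}$, so that $d^{1/p}\to1$ and $e^{-cp}$ is negligible for any fixed $c>0$.

\medskip\noindent{\bf Finite $N$:}
The zero point energy of the transverse oscillators gives $H\ge-\frac14\nabla^2+c_{N,d}|X|$ with $c_{N,d}>0$ \cite{simon,luscher}. We use the standard consequences of this bound. The ground state $\psi_0$ is unique, positive, invariant and of Schwartz class. The partition function $Z(\beta)=\Tr e^{-\beta H}$ is finite, and the thermal density $\mu_\beta(X)=e^{-\beta H}(X,X)/Z(\beta)$ has all moments. This density is the fixed time marginal of the Feynman--Kac probability measure $\nu_\beta$ on loops of period $\beta$. As $\beta\to\infty$ it converges to $\mu=\psi_0^2$.

\medskip\noindent{\bf Convex Potentials:}
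Let $\tilde H=-\frac12\nabla^2+\tilde V$, where $\tilde V-\frac12\omega^2|X|^2$ is convex and $SU(N)$ invariant. We need two known facts.

{\bf I:} The $k$th excitation energy of $\tilde H$ is at least the $k$th excitation energy of the isotropic oscillator of frequency $\omega$. The same holds within the gauge invariant sector.

Indeed, the ground state density of $\tilde H$ is $e^{-\omega|X|^2}$ times a log-concave function \cite[Theorem 6.1]{bl}. The optimal transport map onto it from the oscillator density is therefore a contraction \cite{caf}. Composition with this map preserves $L^2$ norms and does not increase Dirichlet forms, so the min-max principle applies \cite{mil}. The map is unique, hence equivariant, which gives the statement about invariant states.

{\bf II:} The loop measure $\tilde\nu_\beta$ of $\tilde H$ obeys the logarithmic Sobolev inequality. That is, if $d\nu/d\tilde\nu_\beta\propto e^{-\mathcal W}$, then
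\[ \mathrm{Ent}(\nu|\tilde\nu_\beta)\le\frac1{2\omega^2}\,\E_\nu\int_0^\beta\Big|\frac{\delta\mathcal W}{\delta X(t)}\Big|^2dt .\]
This is the dimension free Bakry--\'Emery criterion \cite{be}, since the action is uniformly convex on $L^2(dt)$ with constant $\omega^2$.

\section{Dynamical Mass Generation via Gaussian Resampling}

For $0<\epsilon<1$ define the compact, $SU(N)\times O(d)$ invariant set
\begin{equation}\label{Omega}
\Omega=\big\{X:\ \|2\kappa S-1\|\le\epsilon,\quad\|2\kappa\Phi-\pi_0\|\le\epsilon,\quad\kappa\|\Gamma\|\le\epsilon\big\}.
\end{equation}
On $\Omega$ we have $\|M-1\|\le2\epsilon$ as operators on $\g$, so every mode feels a mass close to one. This section proves the following.

\begin{proposition}\label{conc}
Fix $\epsilon$. There is $c_\epsilon>0$ such that, for $\min(N,d)$ large enough and all $\beta\ge2\log n$,
\[ \mu_\beta(\Omega^c)\le e^{-c_\epsilon p},\qquad \|X_i\|_{100}\le C\sqrt N\ \text{ under }\mu_\beta .\]
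The same bounds hold under $\mu$.
\end{proposition}

\subsection{The Gap Equation as a System of Inequalities}

Under $\nu_\beta$, conditionally on the other loops, the loop $X_i$ is a centered Gaussian. Its action is $\frac12\mathcal E_i$, where
\[ \mathcal E_i(u)=\int\big(|\dot u|^2+\langle u,M_i(t)u\rangle\big)dt,\qquad M_i=\kappa\sum_{j\ne i}\ad^2_{X_j}.\]
Start from a sample of $\nu_\beta$, and resample the loops $i=1,\dots,d$ in turn from these conditional laws. Each step preserves $\nu_\beta$. Let $\mathcal F_i$ be the history up to step $i$, and let $G_i$ be the conditional covariance of $X_i(0)$ used at step $i$. The final configuration at time zero has law $\mu_\beta$, and it can be written as
\begin{equation}\label{rep}
X_i=G_i^{1/2}\xi_i .
\end{equation}
Here $G_i$ is $\mathcal F_{i-1}$ measurable, and $\xi_i$ is a standard Gaussian in $\g$ independent of $\mathcal F_{i-1}$.

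Let $g_-$ and $g_+$ be the smallest and largest of all the eigenvalues of $2G_1,\dots,2G_d$. Let $a$ and $b$ be the smallest and largest eigenvalues of $M_d$ in the final configuration (\ref{rep}). By symmetry, the extreme eigenvalues $a(t),b(t)$ of the operator $M_i(t)$ used at step $i$ have the same laws as $a,b$.

\medskip\noindent{\bf The Propagator in Terms of the Mass:}
We have $\langle v,G_i^{-1}v\rangle=\min\{\mathcal E_i(u):u(0)=v\}$. For $k>0$ the trial loop $e^{-k|t|}v$, $|t|\le\beta/2$, gives
\[ \|G_i^{-1}\|\le k+\bar b/k,\qquad\bar b=k\int e^{-2k|t|}b(t)\,dt,\qquad\|\bar b\|_q\le\|b\|_q .\]
Markov's inequality, and separately the choice $k^2=\|b\|_q$, yield
\begin{equation}\label{G1}
\Pb(g_-<1/k)\le d\,\big(\|b\|_q/k^2\big)^q,\qquad\|1/g_-\|_q\le d^{1/q}\|b\|_q^{1/2}.
\end{equation}

For the opposite bound let $\phi$ be the periodic Green function of $-\partial_t^2+k^2$. Cauchy--Schwarz applied to $u(0)=\int(\dot\phi\dot u+k^2\phi u)$ gives $\|G_i\|\le\int(\dot\phi^2+k^4\phi^2/a(t))$. Take $k^{-2}=\|1/a\|_q$ and use
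\[ \int(\dot\phi^2+k^2\phi^2)=\phi(0)=\frac{\coth(k\beta/2)}{2k}\le\frac1{2k}+\frac1{\beta k^2}.\]
The result is
\begin{equation}\label{G2}
\|g_+\|_q\le d^{1/q}\Big(\|1/a\|_q^{1/2}+\frac2\beta\|1/a\|_q\Big).
\end{equation}

\noindent{\bf The Mass in Terms of the Propagator:}
By (\ref{cas}), the operator $\kappa\sum_{i<d}\E[\ad^2_{X_i}|\mathcal F_{i-1}]$ lies between $g_-$ and $g_+$. Its difference from $M_d$ is $\kappa\sum_{i<d}s_i^2D_i$, where
\[ s_i^2=\max_{j\le i}\|G_j\|,\qquad U_i=X_i/s_i,\qquad D_i=\ad_{U_i}^2-\E[\ad_{U_i}^2|\mathcal F_{i-1}].\]
The $s_i^2$ increase and are at most $g_+/2$. Summation by parts therefore bounds the difference by $g_+\Theta$, where $\Theta=\kappa\max_k\|\sum_{i\le k}D_i\|$. Lemmas \ref{gauss} and \ref{dom} of the appendix show that $\kappa$ times each partial sum is $o(1)$ in $L^{12p}$, and the maximum costs a factor $d^{1/(12p)}$. Hence
\begin{equation}\label{G3}
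g_--\Theta g_+\le a\le b\le(1+\Theta)g_+,\qquad\|\Theta\|_{12p}=o(1).
\end{equation}

\subsection{Lifting the Flat Directions}

The lower bound in (\ref{G3}) is useless if $g_+/g_-$ is very large, as it might be in a phase spread along the flat directions. The next estimate will exclude such a phase.

\begin{lemma}\label{small}
There are absolute constants $t_0,d_0$ such that, for $t\ge t_0$ and $d\ge d_0$,
\[ \Pb\big(a<1/t,\ b\le t^2,\ g_-\ge t^{-7/8}\big)\le t^{-Nd/40}.\]
\end{lemma}

\begin{proof}
Call a pair of orthogonal projections $Q\le Q'$ on $\mathbb C^N$ \emph{admissible} if their ranks satisfy $1\le k\le k'\le\min(8k,N/2)$. Put
\[ e(Q,Q')=\kappa\sum_{i<d}|(1-Q')X_iQ|^2 .\]

\emph{Step 1: if $e(Q,Q')\ge hk$ for all admissible pairs, then $a\ge h/64$.}
We use the dyadic truncation familiar from Cheeger and Maz'ya inequalities. Diagonalize $Y\in\g$, with eigenvalues $y_r$. Then
\[ \langle Y,M_dY\rangle=\sum_{r,s}w_{rs}(y_r-y_s)^2,\qquad w_{rs}=\kappa\sum_{i<d}|(X_i)_{rs}|^2 .\]
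Subtract a median from $y$, and let $z$ be the positive or the negative part of the result, whichever has the larger norm. Then $z$ has at most $N/2$ non-zero entries, $|z|^2\ge|Y|^2/2$, and $|z_r-z_s|\le|y_r-y_s|$.

For $l\in\mathbb Z$ let $I_l=\{r:z_r>2^l\}$ and $k_l=\#I_l$. Then $\Sigma:=\sum_l4^lk_l\ge|z|^2/3$. The levels with $k_{l-1}>8k_l$ contribute at most $\Sigma/2$. For every other level with $k_l\ge1$, the sets $I_l\subset I_{l-1}$ define an admissible pair. For given $r,s$, the sum of $4^l$ over the levels with $r\in I_l$ and $s\notin I_{l-1}$ is at most $\frac{16}3(z_r-z_s)^2$. Therefore $h\Sigma/2\le\frac{16}3\langle Y,M_dY\rangle$, which proves the claim.

\emph{Step 2: reduction to a net.}
Let $v$ be a unit vector and $v_r$ an orthonormal basis. Since $\Tr X_i=0$, we have $\sum_r|[X_i,vv_r^*]|^2\ge N|X_iv|^2$. Hence $\kappa\|\sum_{i<d}X_i^2\|\le b$.

For given ranks, the admissible pairs have a $t^{-3/2}$-net in operator norm with at most $(Ct^{3/2})^{16Nk}$ elements. It is obtained from a net of $N\times k'$ isometries. On the event in the lemma, Step 1 gives a pair with $e<64k/t$. Moving to a nearest pair of the net changes $\sqrt e$ by at most $(1+\sqrt2)\sqrt{bk/t^3}$. So some pair of the net has $e\le121k/t$.

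\emph{Step 3: a fixed pair.}
Replace $G_i$ in (\ref{rep}) by the identity whenever $2G_i$ has an eigenvalue below $t^{-7/8}$. This changes nothing on our event. The blocks $\sqrt2(1-Q')X_iQ$, $i<d$, are the coordinates of an orthogonal projection of $X$, of real dimension
\[ L=2k(N-k')(d-1)\ge kN(d-1).\]
By successive conditioning, their joint density is at most $(Ct^{7/8})^{L/2}$. The condition $e\le121k/t$ confines them to a ball of squared radius $242L/t$, whose volume is at most $(C/t)^{L/2}$.

For large $t$, the probability in the lemma is thus at most
\[ \sum_{k\ge1}8k\,(Ct^{3/2})^{16Nk}\,(Ct^{-1/8})^{kN(d-1)/2}.\]
This is below $t^{-Nd/40}$ when $t$ and $d$ are large.
\end{proof}

\subsection{Solution of the Inequalities}

We now prove Proposition \ref{conc}. Let $B=\|b\|_{4p}$, which is finite. Lemma \ref{small}, Markov's inequality for $b$, and (\ref{G1}) with $k=t^{7/8}$ give
\[ \Pb(1/a>t)\le(d+2)(1+B)^{4p}\,t^{-7p}\qquad(t\ge t_0).\]
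Integrating this tail, $\|1/a\|_{6p}\le C(1+B)^{4/7}$. By (\ref{G3}), H\"older's inequality and (\ref{G2}),
\[ B\le\|1+\Theta\|_{12p}\,\|g_+\|_{6p}\le C(1+B)^{4/7}.\]
Hence $B\le C$. It follows that $b$, $1/a$, $g_+$ and $1/g_-$ are all bounded in $L^{4p}$.

Next, (\ref{G3}) implies $1/a\le1/g_-+\Theta g_+/(ag_-)$. By H\"older's inequality, the last term and $\Theta g_+$ are both $o(1)$ in $L^p$. So (\ref{G1}) and (\ref{G2}) give
\[ \|1/a\|_p\le\|b\|_p^{1/2}+o(1),\qquad\|b\|_p\le\|1/a\|_p^{1/2}+o(1).\]
Both norms are therefore at most $1+o(1)$, and so are $\|g_+\|_p$ and $\|1/g_-\|_p$.

Fix a small $\eta>0$. By Markov's inequality, outside an event of probability $e^{-c_\eta p}$ we have $\|G_i^{1/2}-2^{-1/2}\|\le\eta$ for all $i$. Then
\[ X=\xi/\sqrt2+\eta U,\qquad U_i=C_i\xi_i ,\]
where $C_i=(G_i^{1/2}-2^{-1/2})/\eta$ if this is a contraction, and $C_i=0$ otherwise. Let $\mathcal B$ be any of $S,\Phi,\Gamma$. By Lemmas \ref{gauss} and \ref{dom}, outside a further event of probability $Ce^{-p}$,
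\[ \|U\|_\row+\|\xi\|_\row\le C\sqrt{Nd},\qquad\kappa\|\mathcal B(\xi,\xi)-\E\mathcal B(\xi,\xi)\|\le\eta .\]
Hence $\kappa\|2\mathcal B(X,X)-\E\mathcal B(\xi,\xi)\|\le C\eta$. By (\ref{cas}), $\kappa\E\mathcal B(\xi,\xi)$ equals $1$, $\pi_0$ and $0$ in the three cases, up to $o(1)$. Taking $\eta$ to be a small multiple of $\epsilon$ gives $X\in\Omega$.

The moment bound follows from $\|X_1\|\le g_+^{1/2}\|X_1/s_1\|$, H\"older's inequality and the same two lemmas. The bounds for $\mu$ follow by letting $\beta\to\infty$. \qed

\section{Hamiltonian Analysis of the Matrix Model}

\subsection{Convexity of the Commutator Potential on $\Omega$}

The set $\Omega$ is not convex, so a bound on the Hessian would not be enough. We need to compare any two of its points.

\begin{lemma}\label{convex}
Let $\epsilon$ be small and $\omega^2=1-16\epsilon^{1/3}$. For all $X,X'\in\Omega$,
\[ V(X')\ge V(X)+\langle\nabla V(X),X'-X\rangle+\tfrac12\omega^2|X'-X|^2 .\]
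\end{lemma}

\begin{proof}
Put $Y=X'-X$ and $\bar X=(X+X')/2$, and let primes refer to $X'$. Since $\langle X',MX'\rangle=\langle X,M'X\rangle$,
\[ V(X')-V(X)-\langle\nabla V(X),Y\rangle=\tfrac12\langle Y,MY\rangle+\mathcal R,\qquad\mathcal R=\tfrac12\langle\bar X,(M'-M)Y\rangle .\]
As $M\ge1-2\epsilon$, it suffices to show that $\mathcal R\ge-7\epsilon^{1/3}|Y|^2$.

Set $\eta=\epsilon^{2/3}$. On $\Omega$ we have $\kappa\|X\|^2_\row\le1$ and $\kappa|X|^2\le N$. If $\kappa|Y|^2\ge\eta^2N$, then $|\mathcal R|\le2\epsilon|\bar X||Y|\le2\epsilon^{1/3}|Y|^2$. So assume that $\kappa|Y|^2<\eta^2N$.

Let $c(A)=\sum_{i,j}\Tr A_iA_jY_iY_j$. Expanding $M'-M$ gives
\[ \mathcal R=\tfrac\kappa2|S'-S|^2-2\kappa c(\bar X),\qquad 2c(\bar X)=c(X)+c(X')-\tfrac12c(Y).\]
Now $c(X)=\sum_{i,j}\langle X_iY_j,X_jY_i\rangle$. Applying the bound on $\Gamma$ column by column gives $\kappa|c(X)|\le\epsilon|Y|^2$, and likewise for $X'$. Thus
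\begin{equation}\label{R}
\mathcal R\ge-2\epsilon|Y|^2-\tfrac\kappa2|c(Y)|.
\end{equation}

To bound $c(Y)$ we split $Y$ into a small part and a part of low rank. Let $Q$ be the spectral projection of $\kappa\sum_iY_i^2$ on $[0,\eta]$. Its kernel has dimension at most $\eta N$. Put $L_j=Y_j-QY_jQ$. Then
\[ \operatorname{rank}L_j\le2\eta N,\qquad|L|\le|Y|,\qquad\kappa\|Y-L\|_\row^2\le\eta .\]
The form $\tau(A,B)=\sum_{i,j}\Tr Y_iA_jY_iB_j$ is symmetric, so $c(Y)=\tau(Y-L,Y+L)+\tau(L,L)$. By Cauchy--Schwarz,
\[ \kappa|\tau(Y-L,Y+L)|\le\kappa\,\|Y-L\|_\row|Y|\;\|Y\|_\row|Y+L|\le4\sqrt\eta\,|Y|^2 .\]

For the other term let $\hat L_j=(L_j^2)^{1/2}$. In an eigenbasis of $L_j$ one sees that $|\Tr Y_iL_jY_iL_j|\le\Tr Y_i\hat L_jY_i\hat L_j$, and that the right side is a non-negative quadratic form in $Y_i=X_i'-X_i$. By (\ref{Omega}) and the rank bound,
\[ \kappa|\tau(L,L)|\le2\kappa\sum_j\langle\hat L_j,(\Phi+\Phi')\hat L_j\rangle
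\le2\sum_j\Big(\frac{(\Tr\hat L_j)^2}N+\epsilon|L_j|^2\Big)\le(4\eta+2\epsilon)|Y|^2 .\]
Inserting the last two estimates in (\ref{R}) completes the proof.
\end{proof}

\subsection{Counting the Low Lying States}

\begin{proposition}\label{count}
For $\min(N,d)$ large enough, $H$ has no excited state below $1/2$ and at most $n$ below $1.9$. It has at most $d(d+1)/2$ gauge invariant excited states below $2.9$.
\end{proposition}

\begin{proof}
Fix $\epsilon$ so that $\omega=0.99$, and define
\[ \tilde V(X')=\sup_{X\in\Omega}\Big[V(X)+\langle\nabla V(X),X'-X\rangle+\tfrac12\omega^2|X'-X|^2\Big].\]
This function is invariant, and $\tilde V-\frac12\omega^2|X'|^2$ is a supremum of affine functions. So I and II apply to $\tilde H=-\frac12\nabla^2+\tilde V$.

By Lemma \ref{convex}, $W=V-\tilde V$ vanishes on $\Omega$. Since $W$ is locally Lipschitz, $\nabla W=0$ almost everywhere on $\Omega$. In general $|W|+|\nabla W|\le C(n+|X|^2)^2$. By Proposition \ref{conc} there is a negligible $\delta$ such that
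\[ \int(|W|+|\nabla W|^2)\,d\mu_\beta\le\delta\qquad\text{for all }\beta\ge\beta_0:=2\log n .\]

We first compare the partition functions. We have $d\nu_\beta/d\tilde\nu_\beta=(\tilde Z/Z)\,e^{-\int W\,dt}$. Apply II to bounded truncations of $\int W\,dt$ and pass to the limit. This gives
\[ 0\le\log\frac{\tilde Z(\beta)}{Z(\beta)}-\beta\int W\,d\mu_\beta\le\frac\beta{2\omega^2}\int|\nabla W|^2d\mu_\beta .\]
Hence $|\log(\tilde Z/Z)|\le\beta\delta$ for all $\beta\ge\beta_0$. Letting $\beta\to\infty$ gives $|E_0-\tilde E_0|\le\delta$. Together with I, these bounds give
\[ Z(\beta_0)\,e^{\beta_0E_0}\le e^{2\beta_0\delta}\,(1-e^{-\beta_0\omega})^{-n}\le2 .\]

Now let $\psi$ be a normalized combination of eigenfunctions $\psi_k$ of $H$ with $E_k\le E_0+3$. Pointwise,
\[ |\psi|^2\le\sum_{E_k\le E_0+3}|\psi_k|^2\le2e^{3\beta_0}\mu_{\beta_0}=2n^6\mu_{\beta_0}.\]
On this whole subspace, the quadratic forms of $H-E_0$ and $\tilde H-\tilde E_0$ therefore differ by at most $(2n^6+1)\delta$, which is negligible. By min-max and I, each level of $H$ below $3$ is at least the corresponding oscillator level minus a negligible amount. This also holds within the gauge invariant sector.

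The oscillator has $n$ states at $\omega$, and none of them is gauge invariant. Its gauge invariant states at $2\omega$ correspond to the $d(d+1)/2$ traces $\Tr X_iX_j$. Since $2\omega>1.9$ and $3\omega>2.9$, the proposition follows.
\end{proof}

\section{Sum Rules and the $1/d$ Expansion}

Proposition \ref{count} already gives a gap that is uniform in $N$. We now locate the levels. In this section $\E$, $(\cdot,\cdot)$ and $\|\cdot\|_\mu$ denote the expectation, inner product and norm of $L^2(\mu)$, summed over components for vector valued functions. We write $D^k$ for the tensor of $k$th derivatives. Put $P=-\nabla\log\psi_0$ and
\[ \HH=\psi_0^{-1}(H-E_0)\psi_0=-\tfrac12\nabla^2+P\cdot\nabla,\qquad(f,\HH f)=\tfrac12\E|Df|^2 .\]
Since the gap is at least $1/2$, we have the Poincar\'e inequality
\begin{equation}\label{poin}
\|f-\E f\|_\mu^2\le\E|Df|^2 .
\end{equation}

\subsection{The Mass-Gap}

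Componentwise, $\HH X=P$ and $\HH P=\nabla V$. Let $\rho$ be the spectral measure of $\HH$ in the vector $X$. Integration by parts gives $(X,P)=n/2$ and $(P,\nabla V)=\frac12\E\nabla^2V=\|X\|_\mu^2$. That is,
\begin{equation}\label{sum}
\int x\,d\rho=\frac n2,\qquad\int x^3d\rho=\int d\rho=\|X\|_\mu^2 .
\end{equation}
By H\"older's inequality and Proposition \ref{conc}, $n/2\le\|X\|^2_\mu\le Cn$.

Since $\E X=0$, (\ref{sum}) shows that $\rho$ charges a level $\Delta\in(0,1]$. The components of $X$ form an irreducible representation of dimension $n$, so their projections on this level are linearly independent. By Proposition \ref{count} they exhaust the excited states below $1.9$. Hence
\[ \rho=w\,\delta_\Delta+\rho',\qquad\operatorname{supp}\rho'\subset[1.9,\infty).\]

By symmetry $\E D^2V=s\cdot1$ for some number $s$, while $\nabla V$ and $D^3V$ have mean zero. Apply (\ref{poin}) three times:
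\[ \|\nabla V-sX\|_\mu^2\le|D^4V|^2\le C\kappa^2d^2\sum_{a,b,c,e}\langle[T_a,T_b],[T_c,T_e]\rangle^2\le CN^2 .\]
Here the last sum equals $4N^2(N^2-1)$ by (\ref{cas}). For the normalized measure $\rho/\|X\|_\mu^2$, this says that $x^2-s$ has $L^2$ norm at most $Cd^{-1/2}$. By (\ref{sum}), $x^2$ has $L^{3/2}$ norm one. Therefore $|s-1|\le Cd^{-1/2}$, and
\begin{equation}\label{F}
F:=\nabla V-X=(\HH^2-1)X\qquad\text{satisfies}\qquad\|F\|_\mu\le CN .
\end{equation}
In particular $\rho'$ has mass $O(N^2)$.

Let $h(x)=(x^3-1)/(x^2-1)^2$ for $x\ge1.9$. Extend $h$ by zero on $[0,1]$ and linearly in between, so that it is bounded and Lipschitz. The second rule in (\ref{sum}) becomes the exact gap equation
\begin{equation}\label{gapeq}
w(1-\Delta^3)=\int(x^3-1)\,d\rho'=(F,h(\HH)F).
\end{equation}
The right side is $O(N^2)$, while $w\ge n/2-CN^2$. So $1-\Delta\le C/d$, and part (a) is proved.

For $k=1,2$ it also follows that $|\int(x^k-1)d\rho|\le CN^2$. Consequently
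\begin{equation}\label{mom}
w,\ \|X\|^2_\mu=\frac n2\big(1+O(1/d)\big),\qquad r:=\frac{4\E V}{\|X\|_\mu^2}=\frac{\int x^2d\rho}{\int d\rho}\in[1-C/d,\,1].
\end{equation}
The bound $r\le1$ is again H\"older's inequality.

\subsection{The Gauge Invariant Levels}

We use the monopole and quadrupole sum rules familiar from nuclear physics \cite{blm}. Let $A$ be a real symmetric matrix acting on the index $i$. Put $f=\frac12\langle X,AX\rangle$ and $U=\langle AX,\nabla V\rangle$. For a vector field $u$ write $\mathcal D_u=u\cdot\nabla+\frac12\operatorname{div}u$. Direct computation gives
\[ [H,f]=-\mathcal D_{AX},\qquad[H,[H,f]]=\nabla\cdot A\nabla+U,\qquad[H,[H,[H,f]]]=-\mathcal D_u ,\]
where $u=2A\nabla V+\nabla U$. Hence, for any test function $\varphi$,
\[ (\varphi,\HH f)=\tfrac12(\nabla\varphi,AX),\qquad(\varphi,\HH^3f)=\tfrac12(\nabla\varphi,u).\]
Let $\varrho$ be the normalized spectral measure of $\HH^{1/2}f$. Taking $\varphi=f$ gives the first relation below, and taking a supremum over $\varphi$ gives the second, for any constant $k$:
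\begin{equation}\label{var}
\int x^2d\varrho=\frac{(AX,u)}{\|AX\|_\mu^2},\qquad\int(x^2-k)^2d\varrho\le\frac{\|u-kAX\|_\mu^2}{\|AX\|_\mu^2}.
\end{equation}

\noindent{\bf The Scalar:}
Take $A=1$ and $k=6$. Then $u=6\nabla V$ and $u-6X=6F$. The first quantity in (\ref{var}) is $6r$, and the second is $O(1/d)$.

\medskip\noindent{\bf The Tensor:}
Take $A=\operatorname{diag}(1,-1,0,\dots,0)$ and $k=4$. Let $V_{ij}=\frac\kappa2|[X_i,X_j]|^2$, and let $v=\E V_{12}$. Then $U=2\sum_{j>2}(V_{1j}-V_{2j})$, and
\[ (AX,u)=8(d-1)v+8(d-2)v,\qquad\|AX\|_\mu^2=\tfrac2d\|X\|_\mu^2,\qquad\E V=\tfrac12d(d-1)v .\]
So the first quantity in (\ref{var}) is $(4-\frac2{d-1})r$. Also
\[ u-4AX=4AF+2\kappa(\ad_{X_1}^2-\ad^2_{X_2})X .\]
By (\ref{F}), permutation symmetry and the moment bound of Proposition \ref{conc}, both terms have squared norm $O(N^2/d)$. The second quantity in (\ref{var}) is again $O(1/d)$.

\medskip
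In both cases $\int x^2d\varrho\le k$. There is therefore an excited scalar at some $\Delta_0\le\sqrt6$, and a traceless symmetric multiplet at some $\Delta_2\le2$. Together they contain $d(d+1)/2$ states, so by Proposition \ref{count} there are no other gauge invariant excitations below $2.9$.

Each $\varrho$ thus consists of one atom and a remainder supported in $[2.9,\infty)$. Since $2.9^2>6$, the second estimate in (\ref{var}) shows that the remainder has mass $O(1/d)$ and contributes $O(1/d)$ to $\int(x^2-k)d\varrho$. This integral is itself $O(1/d)$ by (\ref{mom}). The atom therefore sits at $x^2=k+O(1/d)$, which proves part (b).

\subsection{The First Correction to the Mass}

Assume now that $N\ge d\to\infty$. We evaluate (\ref{gapeq}) by splitting $F$ into two approximate eigenvectors of $\HH$. For functions, the symbol $o(N)$ refers to the norm $\|\cdot\|_\mu$.

Let $R=P-X$. Then $(\HH+1)R=F$, so $\|R\|_\mu\le CN$. On a vector field $u$,
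\begin{equation}\label{act}
\HH u=-\tfrac12\nabla^2u+Du\cdot X+Du\cdot R .
\end{equation}
Let $\epsilon\to0$ so slowly that $\mu(\Omega^c)$ remains negligible. Integration by parts, justified with a cutoff, gives $\E|P|^4=\frac12\E\operatorname{div}(|P|^2P)$. Hence $\E|P|^4\le Cn\,\E|DP|^2\le Cn^2$. By this bound and the moments in Proposition \ref{conc}, the set $\Omega^c$ contributes negligibly to every expectation below. We may therefore use (\ref{Omega}) pointwise.

Define a map $J$ from Hermitian matrices to $\g^d$ by $(J\tau)_i=\pi\{\tau,X_i\}$. Its adjoint is $J^*Y=\sum_i\{X_i,Y_i\}$. Put $\sigma=\kappa S-\frac12$ and $\Lambda=\kappa JJ^*\ge0$. Then
\[ F=F^S+F^\Phi,\qquad F^S=J\sigma,\qquad F^\Phi_i=-2\kappa\,\pi\Phi X_i,\qquad DF^S=\pi\{\sigma,\cdot\}+\Lambda .\]
Let $\mathcal G=\sum_{i,j}(\Tr X_iX_j)^2=|\Phi|^2$. On $\Omega$ we have $2\kappa\sqrt{\mathcal G}\le1+\epsilon N$. Also
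\[ J^*J\tau=\{S,\tau\}+2\Phi\tau-\frac4N\sum_iX_i\Tr(\tau X_i),\]
and the last term has norm at most $4\sqrt{\mathcal G}\,|\tau|/N$. So on $\Omega$, in operator norm,
\begin{equation}\label{JJ}
\kappa J^*J=1+\pi_0+o(1).
\end{equation}

\noindent{\bf The Component $F^\Phi$:}
Its derivative is
\[ (DF^\Phi\, Y)_i=-2\kappa\,\pi\Big(\Phi Y_i+\sum_jY_jX_iX_j+\sum_jX_jX_iY_j\Big).\]
On $\Omega$ this has operator norm at most $5\epsilon$. By (\ref{cas}), $\nabla^2F^\Phi=O(d^{-1}+N^{-2})X=o(N)$. Since $F^\Phi$ is cubic, (\ref{act}) gives
\begin{equation}\label{e1}
\HH F^\Phi=3F^\Phi+o(N).
\end{equation}

Regard the three maps in the bracket as acting on all $d$-tuples of matrices. Their squared Hilbert--Schmidt norms are $d\mathcal G$, $N\Tr S^2$ and $N\Tr S^2$. The first is orthogonal to the other two, whose inner product is $\mathcal G$. Restricting to traceless matrices removes only $d$ directions. Thus, on $\Omega$,
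\[ |DF^\Phi|^2=4\kappa^2\big((d+2)\mathcal G+2N\Tr S^2\big)+O(d).\]
By (\ref{poin}) each $\Tr X_iX_j$ has variance $O(N^2)$, so (\ref{mom}) gives $\E\mathcal G=(\frac14+o(1))dN^4$. On $\Omega$, $4\kappa^2\Tr S^2=(1+o(1))N$. Hence $(F^\Phi,\HH F^\Phi)=(\frac32+o(1))N^2$, and (\ref{e1}) yields
\begin{equation}\label{n1}
\|F^\Phi\|_\mu^2=\big(\tfrac12+o(1)\big)N^2 .
\end{equation}

\noindent{\bf The Action of $\Lambda$:}
We claim that
\begin{equation}\label{Lam}
\Lambda F^\Phi=o(N),\qquad\Lambda F^S=F^S+o(N).
\end{equation}
For the first statement it suffices, by (\ref{JJ}), to show that $\zeta=J^*F^\Phi$ satisfies $\kappa\|\zeta\|_\mu^2=o(N^2)$. We have
\[ D\zeta\,Y=\sum_i\{Y_i,F_i^\Phi\}+J^*DF^\Phi\,Y .\]
The first map has squared Hilbert--Schmidt norm at most $4N|F^\Phi|^2$. The second has rank at most $N^2$ and squared operator norm at most $C\epsilon^2/\kappa$. By (\ref{poin}), $\kappa\|\zeta-\E\zeta\|_\mu^2=o(N^2)$.

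The mean $\E\zeta$ is a multiple of the identity with trace $2(X,F^\Phi)$. Pairing (\ref{e1}) with $X$ gives
\[ 2(X,F^\Phi)=(R,F^\Phi)+o(N)\|X\|_\mu=o(N^2\sqrt d).\]
So $\kappa|\E\zeta|^2=o(N^2)$ as well.

For the second statement, (\ref{F}) and (\ref{n1}) give $\|F^S\|_\mu\le CN$. Next, $|\pi_0\sigma|^2=(\kappa|X|^2-N/2)^2/N$ has expectation $O(N/d^2)$, by (\ref{poin}) and (\ref{mom}). With (\ref{JJ}) we obtain
\begin{equation}\label{sig}
\kappa^{-1}\E|\pi_0\sigma|^2=o(N^2),\qquad\kappa^{-1}\E|\sigma|^2=\|F^S\|_\mu^2+o(N^2).
\end{equation}
Therefore $\Lambda F^S-F^S=J(\kappa J^*J-1)\sigma=o(N)$.

\medskip\noindent{\bf The Component $F^S$:}
The field $F^S+X$ is cubic, and $\nabla^2F^S=4X-\nabla^2F^\Phi$. Since $\|\sigma\|\le\epsilon$ on $\Omega$, (\ref{act}) gives
\[ \HH F^S=3F^S+\Lambda R+o(N).\]
To find $R$, let $\alpha=\sqrt5-2$ and $\chi=R-\alpha F^S-\frac14F^\Phi$. Using $(\HH+1)R=F$, (\ref{e1}) and (\ref{Lam}),
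\[ (\HH+1+\alpha\Lambda)\chi=(1-4\alpha-\alpha^2)F^S+o(N)=o(N).\]
Both $\HH$ and $\Lambda$ are non-negative, so pairing with $\chi$ gives $\chi=o(N)$. Hence $\Lambda R=\alpha F^S+o(N)$, and
\begin{equation}\label{e2}
\HH F^S=(1+\sqrt5)F^S+o(N).
\end{equation}

We compute the norm as before. On $\Omega$, (\ref{JJ}) gives $|\Lambda|^2=(1+o(1))N^2$. The map $\pi\{\sigma,\cdot\}$ on $\g^d$ has squared Hilbert--Schmidt norm $2Nd(|\sigma|^2+|\pi_0\sigma|^2)+O(d)$. Its inner product with $\Lambda$ is at most $\epsilon\Tr\Lambda=o(N^2)$ in absolute value. By (\ref{e2}) and (\ref{sig}),
\[ (1+\sqrt5)\|F^S\|_\mu^2=\tfrac12\E|DF^S|^2+o(N^2)=\|F^S\|_\mu^2+\tfrac12N^2+o(N^2).\]
So $\|F^S\|_\mu^2=(\frac1{2\sqrt5}+o(1))N^2$.

\medskip\noindent{\bf The Gap Equation:}
By (\ref{e1}) and (\ref{e2}), $F^\Phi$ and $F^S$ are approximate eigenvectors with distinct eigenvalues, so $(F^\Phi,F^S)=o(N^2)$. Since $h$ is Lipschitz,
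\[ \frac{(F,h(\HH)F)}{N^2}\longrightarrow\frac{h(3)}2+\frac{h(1+\sqrt5)}{2\sqrt5}=\frac{13}{64}+\frac{12-5\sqrt5}{10}.\]
The left side of (\ref{gapeq}) is $(\frac32+o(1))\,dN^2(1-\Delta)$. Therefore
\[ d\,(1-\Delta)\longrightarrow\frac23\Big(\frac{13}{64}+\frac{12-5\sqrt5}{10}\Big)=\frac{449}{480}-\frac{\sqrt5}3 .\]
This proves part (c) and completes the proof of the theorem. \qed

\section{Concluding Remarks}

The theorem confirms the leading mass of \cite{ag}, and it shows that the relative error is of order $1/d$ uniformly in $N$. The coefficient of $1/d$ differs from the two loop value for two reasons. That computation evaluates the sunset graph at zero external momentum. It also omits chains of bubbles, which are of the same order and produce the frequency $\sqrt5$ in (\ref{e2}).

Part (b) also tests the one loop spin chain of \cite{ag}. For two sites, that chain places the scalar above the tensor by $\frac{d}{2(d-1)}m$, which tends to $m/2$. The true splitting is $(\sqrt6-2+O(1/d))\,m$. The trace operator of the chain has eigenvalue $d$, which cancels the small parameter. On states where this operator acts, one loop perturbation theory therefore need not become exact at large $d$.

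Several questions remain open. We have not treated small $d$, where Lemma \ref{convex} is not available. We have bounded the levels uniformly in $N$, but we have not shown that they converge as $N\to\infty$ at fixed $d$. Finally, a Myers term would give the conditional Gaussians of section 3 a non-zero mean, so membranes in background fluxes require an additional argument.

\appendix
\section{Appendix: Gaussian Estimates}

Let $\xi,\xi'$ be independent standard Gaussian vectors in $\g^d$. The methods here are standard. The bound on $\Phi$ is of the type proved in \cite{ht,pisier}, and Lemma \ref{dom} is a decoupling argument \cite{dg}.

\begin{lemma}\label{gauss}
For $1\le q\le12p$ we have $\|\xi_1\|_q\le C\sqrt{N+q}$ and $(\E\|\xi\|_\row^q)^{1/q}\le C\sqrt{Nd}$. Moreover $\kappa\|\mathcal B(\xi,\xi')\|_q=o(1)$ for $\mathcal B=S,\Phi,\Gamma$, and $\kappa\|\sum_i\ad_{\xi_i}\ad_{\xi_i'}\|_q=o(1)$.
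\end{lemma}

\begin{proof}
We use three facts. A symmetric convex body in $\mathbb R^k$ has a $\frac14$-net, in its own norm, of at most $9^k$ points. The supremum of a bilinear or trilinear form over such bodies is at most four times its maximum over the nets. The maximum of $L$ centered Gaussians of variance at most $s^2$ has $L^q$ norm at most $Cs\sqrt{\log L+q}$. These facts give the first two bounds. They also show that $\sup_{|c|=1}\|\sum_jc_j\xi_j\|$, with $c\in\mathbb C^d$, has $L^q$ norm at most $C\sqrt{N+d+q}$.

\emph{The operator $S$.} Given $\xi'$, a matrix element of $S(\xi,\xi')$ between unit vectors is Gaussian with variance at most $\|\xi'\|_\row^2$. Hence $\|S(\xi,\xi')\|_q\le C\sqrt{(N+q)Nd}=o(Nd)$.

\emph{The operator $\Phi$.} It suffices to treat an even $q$ between $12p$ and $12p+2$. By Jensen's inequality we may add independent trace parts, so that the $\xi_i,\xi_i'$ are full GUE matrices. For a word $\xi_I$ of length $q$, Wick's theorem gives $0\le\E\Tr\xi_I\le\E\Tr\xi_1^q$. Also $\sum_I\E\Tr\xi_I=\E\Tr(\sum_i\xi_i)^q=d^{q/2}\,\E\Tr\xi_1^q$. Therefore
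\[ \E\Tr\Phi(\xi,\xi')^q=\sum_I(\E\Tr\xi_I)^2\le d^{q/2}(\E\Tr\xi_1^q)^2 .\]
Since $\Phi(\xi,\xi')$ is Hermitian, $\|\Phi(\xi,\xi')\|_q\le CN^{2/q}\sqrt d\,(N+q)=o(Nd)$.

\emph{The operator $\Gamma$.} View a unit vector $y\in(\mathbb C^N)^d$ as an $N\times d$ matrix, and let $k=\lceil\min(N,d)^{1/2}\rceil$. Split off its $k$ largest singular values, whose sum is at most $\sqrt k$. The remainder lies in the body $\{|y|\le1,\ \|y\|\le k^{-1/2}\}$.

For $y$ in this body and $|z|\le1$, the variable $\langle y,\Gamma(\xi,\xi')z\rangle$ is Gaussian given $\xi'$, with variance at most $\|\xi'\|^2_\row/k$. For a rank one term $y_j=c_jv$, with $|c|=|v|=1$, we use instead
\[ |\langle y,\Gamma(\xi,\xi')z\rangle|\le\|\xi\|_\row\Big\|\sum_j\bar c_j\xi_j'\Big\| .\]
Altogether
\[ \|\Gamma(\xi,\xi')\|_q\le CNd\,k^{-1/2}+C\sqrt{kNd(N+d+q)}=o(Nd).\]

The last claim follows from $\ad_A\ad_BY=ABY+YBA-AYB-BYA$.
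\end{proof}

\begin{lemma}\label{dom}
Let $q\ge1$. For any bilinear $\mathcal B$, $\|\mathcal B(\xi,\xi)-\E\mathcal B(\xi,\xi)\|_q\le2\|\mathcal B(\xi,\xi')\|_q$.

Suppose further that $\xi_i$ is $\mathcal F_i$ measurable and independent of $\mathcal F_{i-1}$. Let $U_i=C_i\xi_i$, where $C_i$ is an $\mathcal F_{i-1}$ measurable contraction. Then $\E f(U)\le\E f(\xi)$ for every convex $f$, and for each $k\le d$,
\[ \Big\|\sum_{i\le k}\big(\ad^2_{U_i}-\E[\ad_{U_i}^2|\mathcal F_{i-1}]\big)\Big\|_q\le2\Big\|\sum_{i\le d}\ad_{\xi_i}\ad_{\xi_i'}\Big\|_q .\]
\end{lemma}

\begin{proof}
Let $u,u'$ be independent copies of a centered Gaussian vector, and let $f$ be convex. By Jensen's inequality, followed by the rotation $(u,u')\mapsto(u+u',u-u')/\sqrt2$,
\[ \E f\big(\mathcal B(u,u)-\E\mathcal B(u,u)\big)\le\E f\big(\mathcal B(u,u)-\mathcal B(u',u')\big)=\E f\big(\mathcal B(u,u')+\mathcal B(u',u)\big).\]
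This proves the first statement.

If $u$ has covariance at most one, it can be made standard by adding an independent centered Gaussian. By Jensen's inequality this can only increase the mean of a convex function of $u$. The same applies to $u'$.

Apply these two steps, conditionally on the past, to the term with the largest index. That term is then replaced by one that is independent of all the others, and averaging over it leaves a convex function of the remaining terms. Backward induction gives the other two statements, with the sum on the right running over $i\le k$. Adding the independent centered terms with $i>k$ can only increase its $L^q$ norm.
\end{proof}

\end{document}
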